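\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}

\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title{The critical Euclidean distortion for the approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $d_n(X)$ be the largest distance from an $n$-dimensional subspace of a Banach space $X$ to Euclidean space. We locate the rate of growth of $d_n(X)$ at which the approximation property breaks down. It holds whenever $d_n(X)=O(\log^*n\,\log\log^*n)$, and it can fail when $d_n(X)=O(\log^*n\,(\log\log^*n)^{1+\varepsilon})$. This answers a question of Johnson and Szankowski. We also prove that every weak Hilbert space satisfies $d_n(X)=O((\log\log n)^\theta)$ for some $\theta<1$, and we give examples in which $\theta$ has to be arbitrarily close to $1$.
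\end{abstract}

\section{Introduction}

This article is about the amount of local Euclidean structure that is needed to force the approximation property. For a finite-dimensional normed space $E$, let $d(E)$ be its Banach--Mazur distance to the Euclidean space of the same dimension. For a Banach space $X$, put
\[
d_n(X)=\sup\{d(E):E\subset X,\ \dim E\le n\}.
\]
This sequence is bounded exactly when $X$ is isomorphic to a Hilbert space. The space $X$ has the \emph{approximation property} (in short, AP) if its identity is a limit of finite rank operators, uniformly on compact sets. After Enflo's counterexample \cite{En}, spaces without the AP were found inside every $\ell_p$ with $p\ne2$ (see \cite{Da,Sz}), and later among asymptotically Hilbertian spaces \cite{CGJ}. On the other hand, Johnson \cite{Jo} found non-Hilbertian spaces all of whose subspaces have the AP.

Johnson and Szankowski \cite{JS} proved that $X$ has the AP as soon as $d_n(X)$ grows slowly enough, their rate being defined by iterating an exponential function. They asked how far this rate can be relaxed, and in particular whether $d_n(X)=o(\log n)$ suffices. Our first result shows that it does not, and identifies the critical rate (see Theorem~\ref{thmAP}). As usual, $\log^*n$ is the number of times that $\log_2$ must be applied to $n$ to reach a value at most $1$.

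\bigskip
\noindent\textbf{Theorem A} The following statements hold:
\begin{enumerate}[label=\rm{(\alph*)}]
\item If $d_n(X)=O(\log^*n\,\log\log^*n)$, then every subspace of $X$ has the AP.
\item For every $\varepsilon>0$ there is a separable reflexive space $X$ without the AP such that $d_n(X)=O(\log^*n\,(\log\log^*n)^{1+\varepsilon})$.
\end{enumerate}
\bigskip

The other general class of spaces all of whose subspaces have the AP is that of Pisier's \emph{weak Hilbert spaces} \cite{P88,P89}. Loosely speaking, in these spaces every finite-dimensional subspace contains a well complemented Euclidean subspace of half its dimension. How fast can $d_n(X)$ grow for such a space? Pisier's work gives $d_n(X)=O(\log n)$. For weak Hilbert lattices, Nielsen and Tomczak-Jaegermann \cite{NT} showed that $d_n(X)$ is eventually smaller than every iterated logarithm. To the best of our knowledge the general case has remained open, and with it the question of whether the criterion of Johnson and Szankowski covers all weak Hilbert spaces (see \cite{JS,JS2}). The answer lies strictly between the two known estimates (see Theorem~\ref{thmWH}).

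\bigskip
\noindent\textbf{Theorem B} The following statements hold:
\begin{enumerate}[label=\rm{(\alph*)}]
\item For every weak Hilbert space $X$ there is $\theta<1$ with $d_n(X)=O((\log\log n)^\theta)$.
\item For every $\theta<1$ there is a weak Hilbert space $X$ with $d_n(X)\gtrsim(\log\log n)^\theta$.
\end{enumerate}
\bigskip

Our arguments are related to the method of Carando, Marceca, Scotti and Tradacete \cite{CMST}. Building on Arendt and Bu \cite{AB}, they detect type 2 and cotype 2 by comparing a vector-valued orthogonal series with its randomized version. Two devices from their argument have counterparts here. The first is to give each term its own block of frequencies, so that the sign of a whole block can be changed without affecting second moments. We use similar blocks to build norms rather than to test them. In both of our examples, a change of signs on the blocks alters the norm of certain vector-valued Walsh polynomials by a large factor, while subspaces of small dimension stay Euclidean. The second device is to replace an orthonormal system by Gaussian variables, which type 2 allows. Theorem~B(a) rests on a version of it that holds in weak Hilbert spaces.

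The telescoping of traces in Theorem~A(b), with characters and random signs, is the scheme of Enflo and Davie \cite{En,Da}. What is new is that each block is exponentially larger than the preceding one, together with a norm that keeps $d_n(X)$ small across such jumps. Theorem~A(a) is an energy increment argument, in the spirit of the regularity lemmas of graph theory. Theorem~B(b) uses Babenko's conditional bases \cite{Ba} and an admissibility condition modelled on that of Tsirelson's space.

The article is organized in the following way. Section~\ref{sec-def} fixes the notation and contains three lemmas on projections, martingales and blocks of characters. Section~\ref{sec-AP} deals with the approximation property. In Section~\ref{sec-WH} we turn to weak Hilbert spaces, and we also see that they may fail the Johnson--Lindenstrauss lemma.

\section{Definitions and general results}\label{sec-def}

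Our general references are the books \cite{LT,P86,P89}. All spaces are real. Euclidean norms are denoted by $|\cdot|$, and $P_W$ is the orthogonal projection onto $W$. The letters $\varepsilon_i$ stand for independent random signs, and $\|\eta\|_2=(\E\|\eta\|^2)^{1/2}$ for a random vector $\eta$. Set $t_0=1$ and $t_{l+1}=2^{t_l}$, so that
\[
\log^*n=\min\{l:t_l\ge n\}.
\]

Random vectors $\eta_1,\dots,\eta_m$ in a finite-dimensional space $E$ are \emph{orthogonal} if $\E f(\eta_i)g(\eta_j)=0$ for all $i\neq j$ and $f,g\in E^*$. Examples are martingale differences and polynomials with disjoint spectra. Applying Pythagoras' theorem to an optimal Euclidean norm on $E$, we get
\begin{equation}\label{orth}
\frac1{d(E)}\Big(\sum_i\|\eta_i\|_2^2\Big)^{1/2}\le\Big\|\sum_i\eta_i\Big\|_2\le d(E)\Big(\sum_i\|\eta_i\|_2^2\Big)^{1/2}
\end{equation}
and, for every choice of signs,
\begin{equation}\label{signs}
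\Big\|\sum_i\eta_i\Big\|_2\le d(E)\Big\|\sum_i\pm\eta_i\Big\|_2 .
\end{equation}

The next lemma is standard. Much better bounds are known, but these are enough for us and their proof is short.

\begin{lemma}\label{proj}
For every Banach space $X$ we have $d_n(X^*)\le3d_{5^n}(X)$. Moreover, each $E\subset X$ with $\dim E\le n$ is the range of a projection of norm at most $3d_{5^n}(X)$.
\end{lemma}

\begin{proof}
Let $G\subset X^*$ have dimension at most $n$. Choosing almost norming vectors for a $\frac12$-net of its unit sphere, we find $F\subset X$ with $\dim F\le5^n$ and
\begin{equation}\label{norming}
\|g\|\le3\|g|_F\|\qquad(g\in G).
\end{equation}
Since $d(F^*)=d(F)$, the first assertion follows.

The dual of the projective tensor product $E^*\otimes_\pi X$ is the space of operators from $X$ to $E$, and the extensions of the trace on $E^*\otimes E$ correspond to projections. By the Hahn--Banach theorem, it is enough to show that
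\[
|\tr S|\le3d_{5^n}(X)\Big(\sum_j\|f_j\|^2\Big)^{1/2}\Big(\sum_j\|x_j\|^2\Big)^{1/2}
\]
whenever $f_j\in X^*$, $x_j\in X$ and $S=\sum_{j=1}^Mf_j|_E\otimes x_j$ maps $E$ into $E$. Let $(a_{ij})$ be the matrix of the orthogonal projection of $\ell_2^M$ onto $\{(f_j(e))_j:e\in E\}$. The vectors $y_i=\sum_ja_{ij}x_j$ belong to $S(E)\subset E$, and $S=\sum_if_i|_E\otimes y_i$. Hence $\tr S=\sum_jg_j(x_j)$, where $g_j=\sum_ia_{ij}f_i$. The $g_j$ span a space $G$ of dimension at most $n$. With $F$ as in \eqref{norming},
\[
\sum_j\|g_j\|^2\le9\sum_j\|g_j|_F\|^2\le9\,d(F)^2\sum_i\|f_i\|^2,
\]
and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

For a martingale, the dimension in \eqref{orth} can be bounded in terms of the number of steps alone.

\begin{lemma}\label{mart}
Suppose that $d_n(X)\le n^{1/4}$ for all large $n$. If $m$ is large enough, every $X$-valued martingale $(\eta_l)_{l=0}^m$ with respect to finite partitions satisfies
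\[
\Big(\sum_{l=1}^m\|\eta_l-\eta_{l-1}\|_2^2\Big)^{1/2}\le4\,d_{2^{m^2}}(X)\,\|\eta_m\|_2 .
\]
\end{lemma}

\begin{proof}
Put $b=(4m)^4$ and build a random tree of height $m$. The root is a random atom of the initial partition. A node of height $l-1$ is an atom of the partition of index $l-1$. It receives $b$ children, drawn independently among the atoms of the next partition with the conditional probabilities. Choose a branch uniformly at random and let $g_l$ be the value of $\eta_l$ on its node of height $l$. Then $(g_l)_l$ has the same distribution as $(\eta_l)_l$.

Let $e_l$ be the average of $\eta_l-\eta_{l-1}$ over the $b$ children of the node of height $l-1$ of the branch. Given that node, $e_l$ is an average of $b$ independent centred vectors. By symmetrization and \eqref{orth},
\[
\|e_l\|_2\le\frac{2d_b(X)}{\sqrt b}\|\eta_l-\eta_{l-1}\|_2\le\frac1{2m}\|\eta_l-\eta_{l-1}\|_2\le\frac1m\|\eta_m\|_2 .
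\]
Given the whole tree, $g_0$ and the vectors $g_l-g_{l-1}-e_l$ are martingale differences. They take values in a space of dimension at most $b^{m+1}\le2^{m^2}$. Applying \eqref{orth} conditionally and integrating, we obtain
\[
\frac12\Big(\sum_l\|\eta_l-\eta_{l-1}\|_2^2\Big)^{1/2}\le d_{2^{m^2}}(X)\Big\|g_m-\sum_le_l\Big\|_2\le2\,d_{2^{m^2}}(X)\|\eta_m\|_2. \qedhere
\]
\end{proof}

\subsection{Blocks of characters}

\begin{definition}
Let $n\ge2$. A family $(\phi(z))_{z\in\Omega}$ of unit vectors in a Euclidean space is \emph{$n$-incoherent} if $|\langle\phi(z),\phi(z')\rangle|\le n^{-2}$ for $z\ne z'$.
\end{definition}

If $S\subset\Omega$ has at most $n$ elements, the Gram matrix of $(\phi(z))_{z\in S}$ is within $1/n$ of the identity in operator norm. So if $\Pi$ is the orthogonal projection onto the span of these vectors, then
\begin{equation}\label{gram}
\Big\|\Pi-\sum_{z\in S}\phi(z)\otimes\phi(z)\Big\|\le\frac1n .
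\end{equation}
In particular, for every vector $x$ and every subspace $E$,
\begin{equation}\label{bessel}
\frac12|\Pi x|^2\le\sum_{z\in S}\langle x,\phi(z)\rangle^2\le2|x|^2,\qquad\sum_{z\in S}|P_E\phi(z)|^2\le2\dim E .
\end{equation}

Blocks of very different sizes can be placed on the same group. This follows from the usual random choice of sets with small bias.

\begin{lemma}\label{blocks}
Let $64\le n_1<\dots<n_m\le2^{n_1}$ be integers and $\Omega=\{-1,1\}^{14n_1}$. There are pairwise disjoint sets $\Lambda_1,\dots,\Lambda_m$ of characters of $\Omega$, with $|\Lambda_i|=n_i^6$, such that for each $i$ the family
\[
\phi_i(z)=n_i^{-3}\big(\chi(z)\big)_{\chi\in\Lambda_i}\in\ell_2^{n_i^6},\qquad z\in\Omega,
\]
is $n_i$-incoherent.
\end{lemma}

\begin{proof}
Draw all the characters independently and uniformly. There are at most $n_m^7\le|\Omega|^{1/2}$ of them, so they are distinct with probability at least $\frac12$. For $z\ne1$, the number $n_i^{-6}\sum_{\chi\in\Lambda_i}\chi(z)$ is an average of independent signs. By Hoeffding's inequality, its modulus exceeds $n_i^{-2}$ with probability at most $2e^{-n_i^2/2}$. These probabilities add up, over $z$ and $i$, to less than $\frac12$. It remains to note that $\langle\phi_i(z),\phi_i(z')\rangle=n_i^{-6}\sum_{\chi\in\Lambda_i}\chi(zz')$.
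\end{proof}

\section{The approximation property}\label{sec-AP}

In this section we prove the following result. Theorem~A corresponds to the choices $\rho(l)=l\log(l+2)$ and $\rho(l)=l\log^{1+\varepsilon}(l+2)$, because a bound on $d_n(X)$ is inherited by subspaces.

\begin{theorem}\label{thmAP}
Let $\rho:\N\to[1,\infty)$ be nondecreasing and of at most polynomial growth.
\begin{enumerate}[label=\rm{(\roman*)}]
\item Suppose that $\sum_{l\le m}1/\rho(l)$ is not $O((\log^*m)^A)$ for any $A$. Then every Banach space with $d_n(X)=O(\rho(\log^*n))$ has the AP.
\item Suppose that $\sum_l1/\rho(l)<\infty$. Then some separable reflexive space with $d_n(X)=O(\rho(\log^*n))$ fails the AP.
\end{enumerate}
\end{theorem}

The only case left undecided is that of a series which diverges no faster than a power of $\log^*m$. Both parts use Grothendieck's criterion \cite[Theorem~1.e.4]{LT}: $X$ fails the AP if and only if there are $x_i\in X$ and $x_i^*\in X^*$ such that
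\begin{equation}\label{groth}
\sum_i\|x_i^*\|\|x_i\|<\infty,\qquad\sum_ix_i^*(x)x_i=0\ \text{ for all }x\in X,\qquad\sum_ix_i^*(x_i)\neq0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thmAP}(i)]
Assume that $X$ fails the AP. After normalizing \eqref{groth}, we have a probability on $\N$ that charges every point, and random vectors $\xi$, $\xi^*$ in the unit balls of $X$, $X^*$, such that
\[
\tau:=\E\langle\xi,\xi^*\rangle\ne0,\qquad\E\langle T\xi,\xi^*\rangle=0\ \text{ for every finite rank operator }T.
\]
We construct finer and finer partitions $\mathcal F_l$ of $\N$, where $\mathcal F_l$ has at most $t_{2l+4}$ atoms. We write $\xi_l=\E(\xi|\mathcal F_l)$ and $\xi_l^*=\E(\xi^*|\mathcal F_l)$. Let $\mathcal F_0$ be trivial, and suppose that $\mathcal F_{l-1}$ has at most $a=t_{2l+2}$ atoms. By Lemma~\ref{proj} there is a projection $P_l$ onto the span of the values of $\xi_{l-1}$ with $\|P_l\|\le3d_{5^a}(X)$. Thus
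\begin{equation}\label{Pl}
\|P_l\|\le3\cdot5^a\qquad\text{and}\qquad\|P_l\|\lesssim\rho(2l+4).
\end{equation}
A ball of radius $3\cdot5^a$ in the range of $P_l$ can be split into at most $(1+12l\,5^a)^a$ sets of diameter at most $1/l$. We obtain $\mathcal F_l$ by refining $\mathcal F_{l-1}$ according to the set that contains $P_l\xi$, and by making $\{l\}$ an atom. Since $a\ge\max\{l,2^{16}\}$, the number of atoms is at most
\[
2a(1+12l\,5^a)^a\le2^{4a^2}\le2^{2^a}=t_{2l+4}.
\]

By construction $\|P_l\xi-P_l\xi_l\|\le1/l$ everywhere, and hence $|\E\langle P_l\xi_l,\xi^*\rangle|\le1/l$. Martingale differences are orthogonal and $P_l\xi_{l-1}=\xi_{l-1}$, so
\[
\E\langle P_l\xi_l,\xi^*\rangle=\E\langle\xi_{l-1},\xi^*_{l-1}\rangle+\E\langle P_l(\xi_l-\xi_{l-1}),\xi^*_l-\xi^*_{l-1}\rangle .
\]
The first term on the right tends to $\tau$ by dominated convergence. The second one must therefore have modulus at least $|\tau|/2$ for large $l$, and \eqref{Pl} gives
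\begin{equation}\label{incr}
\frac1{\rho(2l+4)}\lesssim\|\xi_l-\xi_{l-1}\|_2\,\|\xi^*_l-\xi^*_{l-1}\|_2\qquad\text{for all large }l.
\end{equation}

By the hypothesis and Lemma~\ref{proj}, both $d_n(X)$ and $d_n(X^*)$ are dominated by a power of $\log^*n$. We may then sum \eqref{incr} over $l\le m$ and apply the Cauchy--Schwarz inequality and Lemma~\ref{mart}. For some $A$ we get
\[
\sum_{l\le m}\frac1{\rho(2l+4)}\lesssim d_{2^{m^2}}(X)\,d_{2^{m^2}}(X^*)\lesssim(\log^*m)^A .
\]
As $\rho$ is nondecreasing, the same bound holds for $\sum_{l\le m}1/\rho(l)$, a contradiction.
\end{proof}

For the second part we need to enlarge a Euclidean norm along a huge family of directions, in a way that subspaces of small dimension do not detect.

\begin{lemma}\label{boost}
Let $(\psi(z))_{z\in\Omega}$ be an $n$-incoherent family in a Euclidean space $H$, where $n\le|\Omega|<\infty$. Let $J,N\in\N$ satisfy $(JN)^J\le n$. Put $s_j=(JN)^j$ and define a norm on $H$ by
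\[
q(x)^2=|x|^2+\sum_{j=0}^{J-1}\ \max_{|S|=s_j}\ \sum_{z\in S}\langle x,\psi(z)\rangle^2 .
\]
Then $d(H,q)\le\sqrt{1+2J}$ and $d_N(H,q)\le\sqrt5$. Moreover,
\begin{equation}\label{q}
J\max_z\langle x,\psi(z)\rangle^2\le q(x)^2\le|x|^2+Jn\max_z\langle x,\psi(z)\rangle^2 .
\end{equation}
\end{lemma}

\begin{proof}
Inequality \eqref{q} is clear, and \eqref{bessel} gives $|x|^2\le q(x)^2\le(1+2J)|x|^2$. Let $E\subset H$ have dimension at most $N$. For $0\le j\le J$, let $S_j$ consist of $s_j$ points at which $|P_E\psi(z)|$ is largest. Set
\[
h_j(x)=\sum_{z\in S_j}\langle x,\psi(z)\rangle^2,\qquad Q(x)=|x|^2+\sum_{j=0}^{J-1}h_j(x).
\]
Then $Q$ is a quadratic form and $Q\le q^2$. By \eqref{bessel}, we have $|P_E\psi(z)|^2\le2N/s_{j+1}$ for $z\notin S_{j+1}$. So for $x\in E$ and $|S|=s_j$,
\[
\sum_{z\in S}\langle x,\psi(z)\rangle^2\le h_{j+1}(x)+\frac{2Ns_j}{s_{j+1}}|x|^2=h_{j+1}(x)+\frac2J|x|^2 .
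\]
Summing over $j<J$ and using $h_J(x)\le2|x|^2$, we find that $q^2\le5Q$ on $E$.
\end{proof}

The following example proves Theorem~\ref{thmAP}(ii).

\begin{example}\label{exAP}
A separable reflexive space $X$ without the AP such that $d_n(X)=O(\rho(\log^*n))$, for $\rho$ as in Theorem~\ref{thmAP}(ii).
\end{example}

\begin{proof}
Put $J_l=\lceil\rho(l)^2\rceil$. Since $\rho$ grows at most polynomially, there is $l_0\ge4$ such that $(J_lt_{l-1})^{J_l}\le t_l$ for $l\ge l_0$. Only such indices are used below. Let $H_l=\ell_2^{k_l}$ with $k_l=t_l^6$.

We apply Lemma~\ref{blocks} to the pair $t_l<t_{l+1}$. It provides a group $\Omega_l$ of order $2^{14t_l}$ and two polynomials with disjoint spectra,
\[
\phi_l:\Omega_l\to H_l,\qquad\phi_l':\Omega_l\to H_{l+1},
\]
both of them $t_l$-incoherent. For $l>l_0$ the space $H_l$ now carries two families, $\phi'_{l-1}$ and $\phi_l$. After multiplying the coordinates of $\phi_l$ by suitable signs, we may assume that
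\begin{equation}\label{cross}
|\langle\phi'_{l-1}(z'),\phi_l(z)\rangle|\le t_l^{-2}\qquad(z'\in\Omega_{l-1},\ z\in\Omega_l).
\end{equation}
Indeed, by Hoeffding's inequality, random signs fail with probability at most $2^{28t_l}\cdot2e^{-t_l^2/2}<1$.

Consider the following two polynomials with values in $H_l\oplus H_{l+1}$. Up to normalization, they differ by the sign of one block:
\[
y_l(z)=\phi_l'(z)+\phi_l(z),\qquad\psi_l(z)=\frac{\phi'_l(z)-\phi_l(z)}{\sqrt2}.
\]
The family $\psi_l$ is $t_l$-incoherent. Let $q_l$ be the norm on $H_l\oplus H_{l+1}$ associated with it in Lemma~\ref{boost}, for $J=J_l$ and $N=t_{l-1}$. We define $X$ as the completion of the space of finitely supported sequences $x=(x_l)_l$, $x_l\in H_l$, under the norm
\[
\|x\|^2=\sum_{l\ge l_0}q_l(x_l,x_{l+1})^2 .
\]

This is a subspace of the $\ell_2$-sum of the spaces $Y_l=(H_l\oplus H_{l+1},q_l)$. Hence it is separable and reflexive, and $d_n(X)\le\sup_ld_n(Y_l)$. If $l>\log^*n$, then $n\le t_{l-1}$ and $d_n(Y_l)\le\sqrt5$. For the remaining $l$ we use $d(Y_l)\le\sqrt{1+2J_l}$. It follows that $d_n(X)=O(\rho(\log^*n))$.

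We now check that $X$ fails the AP. By \eqref{q}, the functional $f_l(z)=\langle\,\cdot\,,\phi_l'(z)-\phi_l(z)\rangle$ has norm at most $\sqrt2/\rho(l)$ on $X$. On the other hand, $y_l(z)$ is orthogonal to $\psi_l(z)$. Together with incoherence and \eqref{cross}, this gives
\[
\langle y_l(z),\psi_i(z')\rangle^2\le2t_i^{-4}\qquad\text{for }i\in\{l-1,l,l+1\}\text{ and all }z'\in\Omega_i .
\]
Only these indices $i$ contribute to $\|y_l(z)\|^2$, and by \eqref{q} each contributes at most $2+2J_it_i^{-3}\le3$. Therefore $\|y_l(z)\|\le3$.

Let $\pi_l$ be the coordinate projection of $X$ onto $H_l$. The characters appearing in $\phi_l$ and $\phi_l'$ are all distinct, so
\begin{equation}\label{tele}
\frac1{|\Omega_l|}\sum_{z\in\Omega_l}f_l(z)\otimes y_l(z)=\frac{\pi_{l+1}}{k_{l+1}}-\frac{\pi_l}{k_l}.
\end{equation}
Write $\pi_{l_0}/k_{l_0}$ as a finite sum of rank one operators and consider
\[
\frac{\pi_{l_0}}{k_{l_0}}+\sum_{l\ge l_0}\frac1{|\Omega_l|}\sum_{z\in\Omega_l}f_l(z)\otimes y_l(z).
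\]
This series of rank one operators converges absolutely, because $\sum_l1/\rho(l)<\infty$. By \eqref{tele} its sum vanishes on finitely supported vectors, hence on $X$. However, the first term has trace $1$ and every $f_l(z)\otimes y_l(z)$ has trace $0$. Thus \eqref{groth} holds.
\end{proof}

\section{The case of weak Hilbert spaces}\label{sec-WH}

Recall that the norm $\gamma_2(U)$ of an operator $U$ is the infimum of $\|\alpha\|\|\beta\|$ over all factorizations $U=\beta\alpha$ through a Hilbert space. We use the following form of Pisier's definition (see \cite[Chapter~12]{P89}).

\begin{definition}\label{defWH}
A Banach space $X$ is a \emph{weak Hilbert space} if there is $K$ with the following property. For every finite-dimensional $E\subset X$ there are a subspace $F\subset E$ with $\dim F\ge\frac12\dim E$ and operators $\alpha:X\to\ell_2$, $\beta:\ell_2\to X$, such that $\|\alpha\|\le K$, $\|\beta\|\le1$ and $\beta\alpha x=x$ for $x\in F$.
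\end{definition}

\begin{theorem}\label{thmWH}
The following statements hold:
\begin{enumerate}[label=\rm{(\roman*)}]
\item If $X$ is a weak Hilbert space, then $d_n(X)=O((\log\log n)^\theta)$ for some $\theta<1$.
\item For every $0<\theta<1$ there are a separable weak Hilbert space $X$ and $c>0$ such that $d_n(X)\ge c(\log\log n)^\theta$ for all $n\ge3$.
\end{enumerate}
\end{theorem}

A space $X$ \emph{satisfies the Johnson--Lindenstrauss lemma} if any $n$ of its points can be mapped linearly into a subspace of $X$ of dimension $O(\log n)$, with their mutual distances preserved up to a constant factor. Johnson and Naor \cite{JN} proved this property for the 2-convexified Tsirelson space, the basic example of a weak Hilbert space. They also showed that it implies $d_n(X)\le2^{2^{O(\log^*n)}}$. Comparing Theorem~\ref{thmWH}(ii) with this bound and with the result of \cite{NT} quoted in the introduction, we obtain the following.

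\begin{corollary}
There is a weak Hilbert space which does not satisfy the Johnson--Lindenstrauss lemma and is not isomorphic to a subspace of a weak Hilbert lattice.
\end{corollary}

We begin with the example, which proves Theorem~\ref{thmWH}(ii).

\begin{example}\label{exWH}
A separable weak Hilbert space with $d_n(X)\gtrsim(\log\log n)^\theta$, for a given $0<\theta<1$.
\end{example}

\begin{proof}
For finitely supported real sequences $a$, consider the Hilbertian norm
\[
\|a\|_Z^2=c_\theta\int_{-\pi}^{\pi}\Big|\sum_la_le^{ils}\Big|^2|\cot(s/2)|^\theta\,ds,
\]
where $c_\theta$ is chosen so that the unit vectors have norm one. The weight belongs to the Muckenhoupt class $A_2$, so the Riesz projection is bounded for it \cite{HMW}. Hence there is $L\ge1$ such that restricting a sequence to any interval multiplies its $Z$-norm by at most $L$. If $I$ is an interval of length $m$, the usual estimates for the Dirichlet kernel give
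\begin{equation}\label{babenko}
\|\mathbf 1_I\|_Z^2\gtrsim m^{1+\theta},\qquad\big\|\big((-1)^l\mathbf 1_I(l)\big)_l\big\|_Z^2\lesssim m^{1-\theta}.
\end{equation}

\emph{The spaces $X_m$.} Put $n_l=2^{8^l}$, so that $n_l=n_{l-1}^8$, and let $H_l$ be Euclidean of dimension $n_l^6$. Fix $m\ge1$, and let $I=\{m+1,\dots,2m\}$ and $H=\bigoplus_{l\in I}H_l$. Lemma~\ref{blocks} applies to $(n_l)_{l\in I}$. It gives a single group $\Omega$ and $n_l$-incoherent polynomials $\phi_l:\Omega\to H_l$ with disjoint spectra.

Let $\mathcal Z$ be the Hilbert space of arrays $c=(c_l(z))_{l\in I,z\in\Omega}$ with $\|c\|^2=\sum_z\|(c_l(z))_l\|_Z^2$. The rows $c_l\in\ell_2(\Omega)$ satisfy
\begin{equation}\label{rows}
\max_l|c_l|\le L\|c\|,\qquad\|c\|\le\sum_l|c_l| .
\end{equation}
A function $\tau:\Omega\to\{m+1,m+2,\dots,\infty\}$ will be called \emph{thin} if $\#\{\tau\le l\}\le n_l$ for all $l\in I$, and \emph{very thin} if $\#\{\tau\le l\}\le n_{l-1}$ for all $l\in I$. If $\tau$ is thin, then $\tau+1$ is very thin. Define $A_\tau:H\to\mathcal Z$ and $S_\tau:\mathcal Z\to H$ by
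\[
(A_\tau x)_l(z)=\mathbf 1_{\{\tau(z)\le l\}}\langle x_l,\phi_l(z)\rangle,\qquad(S_\tau c)_l=\sum_{\tau(z)\le l}c_l(z)\phi_l(z).
\]
Let $\|\cdot\|_0$ be the norm on $H$ whose unit ball is the convex hull of the Euclidean ball and of the images of the unit ball of $\mathcal Z$ under all $S_\tau$ with $\tau$ very thin. We let $X_m$ be $H$ with the norm
\[
\|x\|=\max\Big\{\|x\|_0,\ \max_{\tau\text{ very thin}}\|A_\tau x\|\Big\}.
\]
We will use two rules, in which $\tau$ runs over the very thin functions. To bound an operator $T$ defined on $X_m$, it suffices to bound $T$ on the Euclidean space $H$ and all the $TS_\tau$. To bound an operator $T$ with values in $X_m$, it suffices to bound $T$ into $H$ and all the $A_\tau T$.

Let $\tau$ and $\sigma$ be thin. The diagonal part of $A_\tau S_\sigma$ restricts each sequence $(c_l(z))_l$ to the interval $l\ge\max\{\tau(z),\sigma(z)\}$. The rest acts on the $l$-th row as a matrix of size at most $n_l\times n_l$ with entries bounded by $n_l^{-2}$. By \eqref{rows},
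\begin{equation}\label{AS}
\|A_\tau S_\sigma\|\le L+L\sum_ln_l^{-1}\le2L .
\end{equation}
In particular, for very thin $\tau$ we have $\|A_\tau:X_m\to\mathcal Z\|\le1$ and $\|S_\tau:\mathcal Z\to X_m\|\le2L$.

\emph{The lower estimate.} Given $z\in\Omega$, let $\tau$ be $m+1$ at $z$ and $\infty$ elsewhere. Given $(a_l)_{l\in I}$, let $c$ be the array equal to $a$ at $z$ and to $0$ elsewhere. Then $S_\tau c=\sum_la_l\phi_l(z)$ and $A_\tau S_\tau c=c$. Therefore
\[
\|a\|_Z\le\Big\|\sum_{l\in I}a_l\phi_l(z)\Big\|\le2L\|a\|_Z\qquad\text{for every }z\in\Omega.
\]
The $\phi_l$ have disjoint spectra, so \eqref{signs} and \eqref{babenko} show that $d(X_m)\gtrsim m^\theta$.

Let $X$ be the $\ell_2$-sum of the spaces $X_m$ for $m=1,2,4,8,\dots$, so that each level $l\ge2$ occurs exactly once. Since $\dim X_m\le n_{2m+1}$, we have $d_n(X)\gtrsim(\log\log n)^\theta$.

\emph{Three kinds of operators on $X_m$.} To prove that $X$ is a weak Hilbert space we need the following estimates, which do not depend on $m$.
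\begin{enumerate}[label=\rm{(\alph*)}]
\item If $\sigma$ is thin, then $\gamma_2(S_\sigma A_\sigma)\le12L^4$.
\item If $W=\bigoplus W_l$, where $W_l\subset H_l$ and $|P_{W_l}\phi_l(z)|\le2/n_{l-1}$ for all $l$ and $z$, then $\gamma_2(P_W)\le L$.
\item If $R$ acts on $H_l$ and $\pi_l$ is the coordinate projection, then $\gamma_2(R\pi_l)\le2L\|R:H_l\to H_l\|$.
\end{enumerate}
For (a), let $D$ be the operator on $\mathcal Z$ that keeps only the entries with $l=\sigma(z)$. Then $\|D\|\le L$, and on the range of $D$ the norm of $\mathcal Z$ is the $\ell_2$-norm of the entries. By \eqref{bessel}, we get $\|DA_\sigma:H\to\mathcal Z\|\le\sqrt2$ and $\|S_\sigma D:\mathcal Z\to H\|\le\sqrt2L$. By \eqref{AS} and the two rules, both $DA_\sigma:X_m\to\mathcal Z$ and $S_\sigma D:\mathcal Z\to X_m$ have norm at most $2L^2$. Now (a) follows from
\[
A_\sigma=A_{\sigma+1}+DA_\sigma,\qquad S_\sigma=S_{\sigma+1}+S_\sigma D .
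\]
For (b), let $\tau$ be very thin. By \eqref{rows}, we have $\|A_\tau P_W:H\to\mathcal Z\|\le\sum_l2n_{l-1}^{-1/2}\le1$, and in the same way $\|P_WS_\tau:\mathcal Z\to H\|\le L$. So $P_W$ has norm at most $L$ from $X_m$ to $H$, and at most $1$ from $H$ to $X_m$. For (c), the two rules together with \eqref{bessel} and \eqref{rows} show that $\pi_l:X_m\to H_l$ has norm at most $\sqrt2L$, and that the inclusion $H_l\to X_m$ has norm at most $\sqrt2$.

\emph{The weak Hilbert property.} Let $E\subset X$ have dimension $N$, and let $r\ge1$ be minimal with $N\le n_r$. Let $F$ consist of the vectors of $E$ that vanish at all levels $l\le r-2$. If $r\le3$ then $F=E$. Otherwise the codimension of $F$ in $E$ is at most $\sum_{l\le r-2}n_l^6\le n_{r-1}/2\le N/2$. For each $m$ we will find an operator $U$ on $X_m$ that is the identity on the projection of $F$ to $X_m$, with $\gamma_2(U)$ bounded in terms of $L$ only. The direct sum of these operators then gives the factorization required in Definition~\ref{defWH}.

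For $l\in I$ with $l>r$, the space $F_l=\pi_lF$ has dimension at most $n_{l-1}$. Call $z$ \emph{heavy at level $l$} if $|P_{F_l}\phi_l(z)|>n_{l-1}^{-2}$. There are fewer than $2n_{l-1}^5$ such points, since a set of exactly that many would violate \eqref{bessel}. Let $\sigma(z)$ be the first of these levels at which $z$ is heavy, or $\infty$ if there is none. Then $\#\{\sigma\le l\}\le4n_{l-1}^5\le n_l$, so $\sigma$ is thin.

For the same levels $l$, let $\Pi_l$ be the orthogonal projection onto the span of $\{\phi_l(z):\sigma(z)\le l\}$. Let $W_l$ be spanned by the left singular vectors of $(1-\Pi_l)P_{F_l}$ with singular value at least $1/n_{l-1}$. Then $W_l$ is orthogonal to the range of $\Pi_l$, and
\begin{equation}\label{rest}
|x-\Pi_lx-P_{W_l}x|\le|x|/n_{l-1}\qquad(x\in F_l).
\end{equation}
A unit vector $w\in W_l$ has the form $(1-\Pi_l)x$ with $x\in F_l$ and $|x|\le n_{l-1}$. If $\sigma(z)\le l$, then $\langle w,\phi_l(z)\rangle=0$. If $\sigma(z)>l$, then $z$ is not heavy at level $l$, and $|\Pi_l\phi_l(z)|\le1/n_l$ by \eqref{bessel}. In that case
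\[
|\langle w,\phi_l(z)\rangle|\le n_{l-1}\big(n_{l-1}^{-2}+n_l^{-1}\big)\le2/n_{l-1}.
\]
So (b) applies to $W=\bigoplus W_l$, where we take $W_l=\{0\}$ for $l\le r$.

The operator $S_\sigma A_\sigma$ leaves each $H_l$ invariant, and it vanishes on $H_l$ for $l\le r$. For $l>r$ it is within $1/n_l$ of $\Pi_l$ there, by \eqref{gram}. Hence, by \eqref{rest}, the operator $R_l=(1-S_\sigma A_\sigma-P_{W_l})P_{F_l}$ on $H_l$ has norm at most $2/n_{l-1}$. We set
\[
U=S_\sigma A_\sigma+P_W+\sum_{l\in I,\ l>r}R_l\pi_l+\sum_{l\in I\cap\{r-1,r\}}\pi_l .
\]
This operator is the identity on the projection of $F$ to $X_m$, and (a), (b) and (c) give the desired bound for $\gamma_2(U)$.
\end{proof}

We turn to the upper estimate. For $u:\ell_2^M\to X$ and independent standard Gaussian variables $g_j$, put
\[
[u]=\Big(\sum_j\|ue_j\|^2\Big)^{1/2},\qquad\ell(u)=\Big\|\sum_jg_j\,ue_j\Big\|_2 .
\]
Recall that $\ell(ua)\le\ell(u)\|a\|$ and $\|\sum_j\varepsilon_jue_j\|_2\le\sqrt{\pi/2}\,\ell(u)$. For $v:\ell_2^M\to X^*$ we regard $v^*$ as defined on $X$, so that $v^*u$ is the matrix $(\langle ue_j,ve_i\rangle)_{i,j}$. The singular values of a matrix are written $s_1\ge s_2\ge\cdots$, its trace norm $\|\cdot\|_1$, and its Hilbert--Schmidt norm $\|\cdot\|_{\HS}$. Writing $\|v^*u\|_1=\tr(v^*ua)=\E\langle uag,vg\rangle$ with $a$ orthogonal, we see that
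\begin{equation}\label{gauss}
\|v^*u\|_1\le\ell(u)\,\ell(v).
\end{equation}

We will use the following known results.
\begin{enumerate}[label=\rm{(F\arabic*)}]
\item\label{F1} The number $d(E)$ is the least $C$ such that $[ua]\le C[u]$ for all $M$, all $u:\ell_2^M\to E$ and all orthogonal matrices $a$ \cite[Theorem~2.4]{P86}. By duality, $d_n(X)$ is at most the supremum of $\sum_{i\le n}s_i(v^*u)$ over all $u,v$ with $[u],[v]\le1$.
\item\label{F2} A weak Hilbert space is superreflexive and $K$-convex, and its dual is a weak Hilbert space \cite[Chapters~11, 12 and~14]{P89}. By $K$-convexity, there is $\kappa$ such that every $w:\ell_2^k\to X$ satisfies $\ell(w)\le\kappa\sup\{\tr(v^*w):v:\ell_2^k\to X^*,\ \ell(v)\le1\}$.
\item\label{F3} For a weak Hilbert space $X$ there is $C$ such that every $n$-dimensional $E\subset X$ admits an operator $T$ on $X$ with $T|_E=\mathrm{id}$, $\|T\|\le C$ and $\rank T\le Cn$ (Johnson and Pisier \cite{JP}).
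\item\label{F4} Given a superreflexive space and $\lambda\ge1$, there are $p>1$ and $C$ such that $\|\sum_ly_l\|\le C(\sum_l\|y_l\|^p)^{1/p}$ for every finite basic sequence $(y_l)_l$ with basis constant at most $\lambda$ (James \cite{Ja}).
\end{enumerate}

From now on $X$ is a weak Hilbert space, and $K$ is a constant that works in Definition~\ref{defWH} for both $X$ and $X^*$. Implicit constants depend only on $X$. We first recall the well-known estimate behind the bound $d_n(X)=O(\log n)$:
\begin{equation}\label{weak}
s_j(v^*u)\le\frac{2K}j\,[u][v].
\end{equation}
Indeed, suppose that $s_j>0$ and take a $j$-dimensional subspace of $\ell_2^M$ on which $|v^*uh|\ge s_j|h|$. Definition~\ref{defWH} provides a further subspace, of dimension at least $j/2$, on which $v^*u=(v^*\beta)(\alpha u)$. The two factors have Hilbert--Schmidt norms at most $[v]$ and $K[u]$, so $js_j/2\le K[u][v]$.

Our improvement of \eqref{weak} is the following.

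\begin{proposition}\label{square}
For every $N\in\N$, $u:\ell_2^M\to X$ and $v:\ell_2^M\to X^*$ we have
\[
\sum_{N<i\le N^2}s_i(v^*u)\lesssim[u][v].
\]
\end{proposition}

If $X$ and $X^*$ had type 2, we could replace $[\,\cdot\,]$ by $\ell(\cdot)$ and conclude by \eqref{gauss}. The next lemma is a substitute for type 2. We take random signed sums, and at each step we keep only the Euclidean half of the vectors involved. The point is that six steps are enough to get close to a Gaussian vector.

\begin{lemma}\label{replace}
Let $k\le N^2$, and let $u:\ell_2^M\to X$ and $b:X\to\ell_2^k$ satisfy $[u]\le1$ and $\|bu\|_{\HS}^2\le1/N$. Then there is a contraction $a:\ell_2^k\to\ell_2^M$ such that
\[
\ell(ua)\lesssim1\qquad\text{and}\qquad\|bu\|_1\lesssim1+\|bua\|_1 .
\]
\end{lemma}

\begin{proof}
We have $\|bu\|_1\le\sqrt N$. We may assume that $\|bu\|_1>1$, and so $N\ge2$. Choose a contraction $\Phi:\ell_2^M\to\ell_2^k$ such that the numbers $c_j=\langle bue_j,\Phi e_j\rangle$ add up to $\|bu\|_1$. Let $G=\{j:c_j>|\Phi e_j|^2/k\}$ and $\mu=\sum_{j\in G}c_j$. Since $\sum_j|\Phi e_j|^2\le k$, we have $\mu\ge\|bu\|_1-1>0$. Also $\mu\le\|bu\|_{\HS}\|\Phi\|_{\HS}\le\sqrt N$.

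Pick $j\in G$ with probability $c_j/\mu$, and set $\zeta_0=(\mu/c_j)^{1/2}e_j$ and $\varphi_0=\Phi\zeta_0$. Then $\langle bu\zeta_0,\varphi_0\rangle=\mu$ and $|\varphi_0|^2\le k\mu\le N^3$. We will construct finitely valued random pairs $(\zeta_r,\varphi_r)$ in $\ell_2^M\times\ell_2^k$ such that
\begin{equation}\label{ind}
\begin{gathered}
\E\,\zeta_r\otimes\zeta_r\le\mathrm{id},\qquad\E\,\varphi_r\otimes\varphi_r\le\mathrm{id},\qquad\|u\zeta_r\|_2\le K^r,\\
\|\langle bu\zeta_r,\varphi_r\rangle-2^{-r}\mu\|_2\le3r .
\end{gathered}
\end{equation}
These conditions hold for $r=0$.

Fix an even integer $n$ with $N/2\le n\le N$. Take $n$ independent copies of $(\zeta_r,\varphi_r)$, and let $V:\ell_2^n\to\ell_2^M$ and $Y:\ell_2^n\to\ell_2^k$ be the matrices that have them as columns. Apply Definition~\ref{defWH} to the range of $uV$. We obtain $\alpha$, $\beta$ and an orthogonal projection $P$ of rank $n/2$, all depending on the copies, with $uVP=\beta\alpha uVP$. With a new vector $\varepsilon$ of $n$ independent signs, put
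\[
\zeta_{r+1}=n^{-1/2}\,VP\varepsilon,\qquad\varphi_{r+1}=n^{-1/2}\,Y\varepsilon .
\]
The first two conditions in \eqref{ind} persist, because $VPV^*\le VV^*$. For the third,
\[
\|u\zeta_{r+1}\|_2^2\le\frac1n\E\|\alpha uVP\|_{\HS}^2\le\frac1n\E\|\alpha uV\|_{\HS}^2\le K^2\|u\zeta_r\|_2^2 .
\]
For the last one, write $Y^*buV=2^{-r}\mu\,\mathrm{id}+R$. The diagonal entries of $R$ have second moment at most $9r^2$. By independence, the other entries have second moment at most $\E|bu\zeta_r|^2\le\|bu\|_{\HS}^2\le1/N$. Hence $\E\|R\|_{\HS}^2\le n(3r+1)^2$. Now
\[
\langle bu\zeta_{r+1},\varphi_{r+1}\rangle=\frac{2^{-r}\mu}n\langle P\varepsilon,\varepsilon\rangle+\frac1n\langle RP\varepsilon,\varepsilon\rangle .
\]
Given $P$, the variable $\langle P\varepsilon,\varepsilon\rangle$ has mean $n/2$ and variance at most $n$. Moreover, $\E\langle RP\varepsilon,\varepsilon\rangle^2\le n\,\E|RP\varepsilon|^2\le n\,\E\|R\|_{\HS}^2$. So the left-hand side is at $L_2$-distance at most $\mu/\sqrt n+3r+1\le3(r+1)$ from $2^{-r-1}\mu$. This completes the induction.

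Define $ah=\E\langle\varphi_6,h\rangle\zeta_6$. By \eqref{ind}, $a$ is a contraction and
\[
\|bua\|_1\ge\tr(bua)=\E\langle bu\zeta_6,\varphi_6\rangle\ge\frac\mu{64}-18 .
\]
It remains to estimate $\ell(ua)$. The vector $\varphi_6$ is distributed as $\Psi\varepsilon$, where the columns of $n^3\Psi$ are $n^6$ independent copies of $\varphi_0$ and $\varepsilon$ is an independent vector of signs. We have
\[
\E\|\Psi\|^2\le1+\E\|\Psi\Psi^*-\E\Psi\Psi^*\|_{\HS}\le1+\frac{N^3}{n^3}\le9 .
\]
So every $v:\ell_2^k\to X^*$ satisfies $\|v\varphi_6\|_2^2\le\frac\pi2\E\,\ell(v\Psi)^2\le16\,\ell(v)^2$. Consequently
\[
\tr(v^*ua)=\E\langle u\zeta_6,v\varphi_6\rangle\le4K^6\ell(v),
\]
and \ref{F2} gives $\ell(ua)\le4\kappa K^6$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{square}]
Assume that $N\ge2$, $[u]=1$ and $[v]=1/(2K)$. By \eqref{weak}, the numbers $s_i=s_i(v^*u)$ satisfy $s_i\le1/i$, and so $\sum_{i>N}s_i^2\le1/N$. Adding zero columns, we may suppose that $M\ge N^2$. Let $k=N^2-N$, let $\iota:\ell_2^k\to\ell_2^M$ be an isometry onto the span of the left singular vectors of $v^*u$ with indices in $(N,N^2]$, and put $b=\iota^*v^*$. The sum to be estimated is $\|bu\|_1$. We have $\|bu\|\le1/N$ and $\|bu\|_{\HS}^2\le1/N$. Let $a$ be the contraction given by Lemma~\ref{replace}.

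Since $s_i(v^*ua)\le s_i$, there is an orthogonal projection $Q$ on $\ell_2^k$, with kernel of dimension at most $N$, such that $w=uaQ$ satisfies $\|v^*w\|_{\HS}^2\le1/N$. Then $\ell(w)\lesssim1$ and
\[
\|bu\|_1\lesssim1+\|bua\|_1\le1+N\|bu\|+\|bw\|_1\le2+\|w^*v\|_1 .
\]
We apply Lemma~\ref{replace} once more, this time in $X^*$, to $v$ and $w^*:X^*\to\ell_2^k$. We get a contraction $a'$ with $\ell(va')\lesssim1$ and $\|w^*v\|_1\lesssim1+\|w^*va'\|_1$. Finally, \eqref{gauss} gives $\|w^*va'\|_1\le\ell(w)\ell(va')\lesssim1$.
\end{proof}

Proposition~\ref{square} and \ref{F1} already give $d_n(X)=O(\log\log n)$. To finish, we lower the exponent by means of superreflexivity.

\begin{proof}[Proof of Theorem \ref{thmWH}(i)]
There is an integer $\lambda$ with the following property. For any $E\subset X$ and $G\subset X^*$ of dimension at most $n$, there is an operator $T$ on $X$ with $T|_E=\mathrm{id}$, $T^*|_G=\mathrm{id}$, $\|T\|\le\lambda$ and $\rank T\le\lambda n$. Indeed, by \ref{F2} and \ref{F3} we can find $T'$ fixing $E$ and $T''$ whose adjoint fixes $G$. We then define $T$ by $1-T=(1-T'')(1-T')$.

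Let $N_0=4\lambda$ and $N_{l+1}=N_l^2$. Fix $m$, and fix $u,v$ with $[u],[v]\le1$ and $M\ge N_{m+1}$. Let $\Pi_l$ be the orthogonal projection onto the span of the first $N_l$ right singular vectors of $v^*u$. Choose $T_0,\dots,T_{m+1}$ successively, so that $T_l$ fixes the ranges of $u\Pi_l$ and $T_{l-1}$, and $T_l^*$ fixes the range of $T_{l-1}^*$. Here $T_{-1}=0$. By induction we may arrange that
\[
\|T_l\|\le\lambda,\qquad\rank T_l\le2\lambda N_l\le N_{l+1}/2,\qquad T_lT_j=T_jT_l=T_j\quad(j<l).
\]

For $1\le l\le m$ put $D_l=T_{l+1}-T_{l-1}$. The matrices $v^*u\Pi_{l+1}$ and $v^*D_lu\Pi_{l+1}$ differ by one of rank at most $N_l/2$. Thus, by \eqref{weak} and Proposition~\ref{square},
\begin{equation}\label{level}
\sum_{N_l<i\le N_{l+1}}s_i(v^*u)\le\sum_{N_l/2<i\le N_l^2}s_i(v^*D_lu)\lesssim[D_lu].
\end{equation}

Regard $u$ as the element $(ue_j)_j$ of $\ell_2(X)$, and let operators act coordinatewise. Choose $f_l$ in the unit ball of the superreflexive space $\ell_2(X^*)$ with $[D_lu]=\langle D_lu,f_l\rangle$. Put $y_l=D_l^*f_l$, so that $\|y_l\|\le2\lambda$. We have $T_{l+2}^*y_j=y_j$ for $j\le l$, and $T_{l+2}^*y_j=0$ for $j\ge l+4$. Hence the nonzero $y_l$ with $l$ in a fixed class modulo $4$ form a basic sequence with constant at most $\lambda$. By \ref{F4}, there is $p>1$, depending only on $X$, such that
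\[
\sum_{l=1}^m[D_lu]\le\Big\|\sum_{l=1}^my_l\Big\|\lesssim m^{1/p}.
\]
Together with \eqref{weak} and \eqref{level}, this gives $\sum_{i\le N_{m+1}}s_i(v^*u)\lesssim m^{1/p}$. Since $\log\log N_{m+1}$ is comparable to $m$, the result follows from \ref{F1} with $\theta=1/p$.
\end{proof}

\end{document}
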